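\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Newt}{\operatorname{Newt}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\MV}{\operatorname{MV}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\irr}{\operatorname{irr}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
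\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title{Twist Automorphisms and Weyl Skew Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find generators for the automorphism groups of two skew fields over an algebraically closed field: the skew field of the quantum plane, when $q$ is not a root of unity, and the first Weyl skew field, in characteristic zero. In the quantum case, every automorphism is an inner automorphism composed with a twist automorphism, that is, with a product of mutations and monomial maps. In the Weyl case, the generators are the inner automorphisms, the Fourier transform, the M\"obius transformations and the twists by connections of rank one. We also show that the surjectivity of an endomorphism of the quantum skew field can be read from two Newton polygons.
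\end{abstract}

\section{Introduction}

\subsection{Background}

\subsubsection*{Weyl skew fields}

The Noether--Castelnuovo theorem gives generators for the automorphism group of the field $\mathbb{C}(x,y)$. For the subgroup preserving the bracket $\{x,y\}=xy$, Blanc \cite{Bl} proved a conjecture of Usnich \cite{Us}: it is generated by the torus, by $\mathrm{SL}_2(\Z)$ and by one cluster mutation.

The two basic noncommutative analogs of $\mathbb{C}(x,y)$ are the skew field $\cF$ of the quantum plane $xy=qyx$ and the skew field $\cD$ of the Weyl algebra $\partial x-x\partial=1$. Dixmier \cite{Di} found generators for the automorphism group of the Weyl algebra. The skew fields are harder to control. For instance, $\cD$ contains a free subalgebra \cite{ML}.

Alev and Dumas \cite{AD} studied the elementary automorphisms of $\cF$ and the automorphisms of its completions. Artamonov and Cohn \cite{AC} described endomorphisms of $\cF$ up to conjugation by a Laurent series, which need not belong to $\cF$. Fryer \cite{Fr,Fr2} showed that $\cF$ has endomorphisms which are not surjective. These works leave open whether the elementary and inner automorphisms generate $\Aut\cF$. To our knowledge, no generating set was known for either $\Aut\cF$ or $\Aut\cD$.

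\subsubsection*{Twist automorphisms}

Kimura, Qin and Wei \cite{KQW} construct automorphisms of quantum cluster algebras in two steps. A sequence of mutations moves one quantum torus to another inside a fixed skew field, and a monomial \emph{variation map} identifies the two tori. They call the composite a twist automorphism, and they study it by following degrees through changes of seeds.

We show that every automorphism of $\cF$ has a similar form, up to an inner one. To an arbitrary automorphism we attach a lattice polygon. We follow it through changes of seeds until it collapses to a segment.

\subsection{Main results}

\subsubsection*{Preliminaries}

Let $\kk$ be an algebraically closed field, and let $q\in\kk^\times$ have infinite order. Put
\[
A=\kk\langle x^{\pm1},y^{\pm1}\rangle/(xy-qyx),\qquad \cF=\Frac A,\qquad X^m=x^{m_1}y^{m_2}.
\]
The Newton polygon of $0\neq a\in A$ is denoted by $\Newt(a)$.

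Since $A$ is simple, the endomorphisms of $\cF$ correspond to the pairs $(f,g)$ of nonzero elements with $fg=qgf$. We call such a pair a \emph{seed} if it generates $\cF$ as a skew field. Thus seeds correspond to automorphisms. Two kinds of automorphisms are evident:
\begin{itemize}\itemsep=0pt
\item the \emph{variation maps} $(x,y)\mapsto(\alpha X^m,\beta X^n)$, where $\alpha,\beta\in\kk^\times$ and $\det(m,n)=1$;
\item the \emph{mutation} $(x,y)\mapsto(x,y(1+x))$.
\end{itemize}
They generate a group $\Tw$, whose elements we call \emph{twist automorphisms}. Compared with \cite{KQW}, we allow every unimodular monomial map, and scalars take the place of frozen factors. By factoring $r$ into linear factors, we see that $\Tw$ contains $(x,y)\mapsto(x,y\,r(x))$ for every $r\in\kk(x)^\times$.

\subsubsection*{Constructions and results}

\begin{Theorem}\label{thm:q}
Let $f,g\in\cF^\times$ satisfy $fg=qgf$, and write $f=a^{-1}b$ with $a,b\in A$. The following statements are equivalent.
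\begin{itemize}\itemsep=0pt
\item[$(1)$] The pair $(f,g)$ generates $\cF$.
\item[$(2)$] Exactly two primitive linear forms on $\Z^2$ have the same minimum on $\Newt(a)$ as on $\Newt(b)$.
\item[$(3)$] There are $\psi\in\Tw$ and $e\in\cF^\times$ such that $f=e\psi(x)e^{-1}$ and $g=e\psi(y)e^{-1}$.
\end{itemize}
In particular, $\Aut\cF$ is generated by the inner automorphisms, the variation maps and one mutation.
\end{Theorem}

\begin{Theorem}\label{thm:weyl}
Assume that $\kk$ has characteristic zero. The automorphism group of the first Weyl skew field $\cD$ is generated by the inner automorphisms and the maps
\begin{equation}\label{eq:elementary}
(x,\partial)\mapsto(x,\partial+r(x)),\qquad (x,\partial)\mapsto\big(\gamma(x),\gamma'(x)^{-1}\partial\big),\qquad (x,\partial)\mapsto(\partial,-x),
\end{equation}
where $r\in\kk(x)$ and $\gamma\in\mathrm{PGL}_2(\kk)$.
\end{Theorem}

Both proofs use a simple module $V$ over $A\otimes\kk(c)$, which plays the role of the generic fiber $\{f=c\}$. It is a submodule of the skew field, and so are its dual $V^\vee$ and the product $V\otimes_AV^\vee$. Elements of this product can therefore be expanded in powers of $g$. A residue formula for these expansions shows that two general fibers meet only at infinity (Theorem~\ref{thm:key} and Proposition~\ref{prop:key}). This forces a large multiplicity at infinity, and a change of seeds then lowers the degree of $V$.

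We do not determine the relations among the generators.

\begin{Remark}[earlier work]
Birational maps of noncommutative surfaces that are built from blowups are studied in \cite{PV,Ra}. An abstract automorphism comes with no such description, and Theorem~\ref{thm:key} and Proposition~\ref{prop:key} serve in its place. They are the main new step.

The reductions that follow them adapt known arguments. Section~\ref{sec:reduction} is a version of Noether's inequality, using the polygon mutations of \cite{ACGK}; compare \cite{Bl,HK} and the $q$-middle convolution of \cite{SY}. Section~\ref{sec:katz} follows Arinkin's version \cite{Ar} of Katz's algorithm \cite{Ka2}, modified so that every step is defined over $\kk$. Section~\ref{sec:prelim} contains forms of standard facts on $q$-difference equations; compare \cite{RS}. The description of a singularity by two lattices in Section~\ref{sec:change} is in the spirit of \cite{AB,HC}.
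\end{Remark}

\subsection{Contents}

Section~\ref{sec:prelim} treats modules over the quantum torus. In Section~\ref{sec:fiber}, we construct the generic fiber and bound its area. In Section~\ref{sec:twist}, we study its mutations and prove Theorem~\ref{thm:q}. Section~\ref{sec:weyl} proves Theorem~\ref{thm:weyl}, and Section~\ref{sec:examples} gives examples.

\subsection{Convention}

Homomorphisms and unmarked tensor products are over $\kk$. Modules are right modules unless stated otherwise, and we freely use the left analogs of our statements. Polygons are convex, and may be segments or points. We write $[n]_+=\max(n,0)$ and
\[
\MV(\Delta,\Delta')=\Area(\Delta+\Delta')-\Area\Delta-\Area\Delta'.
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum tori and directions}\label{sec:tori}

For a field $F\supset\kk$, put $A_F=A\otimes F$. It is a simple noetherian domain of Krull and global dimension one \cite{MP}. Hence torsion-free modules are flat. We call a module \emph{holonomic} if it is finitely generated and torsion. Such modules have finite length, and $V\mapsto V^\vee=\Ext^1(V,A_F)$ is an exact duality between holonomic right and left modules. The modules $A_F/aA_F$, $a\neq0$, are called \emph{principal}.

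A \emph{direction} is a surjective valuation $v\colon\cF^\times\to\Z$ which is trivial on $\kk^\times$.

\begin{Lemma}\label{lem:directions}
In every seed, a direction satisfies $v\big(\sum c_mX^m\big)=\min\{v(X^m)\mid c_m\neq0\}$. This identifies the directions with the primitive linear forms on $\Z^2$.
\end{Lemma}

\begin{proof}
Conjugation by monomials preserves $v$, and it acts on the $X^m$ through distinct characters. So each term of a Laurent polynomial is a linear combination of conjugates of that polynomial. This gives the formula.

Conversely, given a primitive form $v$, choose monomials $t,z$ with
\begin{equation}\label{eq:tz}
tz=qzt,\qquad v(t)=0,\qquad v(z)=1.
\end{equation}
Then $\cF$ embeds in $\cF_v=\kk(t)((z))$, and the order in $z$ is the required valuation.
\end{proof}

For a direction $v$, we always choose $t,z$ as in \eqref{eq:tz}. The \emph{$v$-face} of a polygon is the face where $v$ is minimal. The exponent of $t$ points along it counterclockwise.

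\subsection{Local modules and polygons}

Let $V$ be a holonomic $A_F$-module. Choose a finitely generated $F[t^{\pm1}]$-submodule $V_0$ which generates $V$. Put
\[
V^{\geq n}=\sum_{j\geq n}V_0z^j,\qquad V_v=\varprojlim V/V^{\geq n},\qquad \widehat A_v=F[t^{\pm1}]((z)).
\]
The element $z$ is normal in the noetherian ring $F[t^{\pm1}][z]$. By the Artin--Rees lemma, $V_v=V\otimes_{A_F}\widehat A_v$. In particular, $V_v$ is independent of the choices and is exact in $V$. Define
\[
\ell_v(V)=\dim_{F((z))}V_v=\dim_FV^{\geq0}/V^{\geq1}.
\]
Suppose that $V=A_F/aA_F$, with $a=a_0(t)+a_1(t)z+\cdots$ and $a_0\neq0$. Then $V^{\geq0}/V^{\geq1}=F[t^{\pm1}]/(a_0)$. So $\ell_v(V)$ is the lattice length of the $v$-face of $\Newt(a)$. Every holonomic module is a quotient of a finite sum of principal ones, so $\ell_v$ is always finite.

\begin{Lemma}\label{lem:principal}
Let $V$ be simple. If $V$ has nonzero $F[t]$-torsion, then $V\simeq A_F/P(t)A_F$ with $P$ irreducible. Otherwise, take $0\neq e\in V$, and let $a\in A_F$ generate the annihilator of $e$ in the principal ideal domain $F(t)[z^{\pm1}]$. Then the surjection $A_F/aA_F\to V$ has an $F[t]$-torsion kernel.

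Consequently, principal modules generate the Grothendieck group of holonomic modules.
\end{Lemma}

\begin{proof}
In the first case, $V$ is a quotient of some $A_F/P(t)A_F=\bigoplus_n(F[t]/P)z^n$. The summands are pairwise non-isomorphic simple $F[t]$-modules permuted transitively by $z$, so this module is simple. In the second case, the surjection becomes an isomorphism after tensoring with $F(t)$.
\end{proof}

By Lemma~\ref{lem:principal}, identities that are additive in $V$ may be checked on principal modules. In particular, $\sum_v\ell_v(V)v=0$.

\begin{Definition}
The \emph{polygon} $\Delta(V)$ is the lattice polygon, unique up to translation, whose $v$-face has lattice length $\ell_v(V)$ for every $v$.
\end{Definition}

In the same way, $\Delta(V^\vee)=\Delta(V)$, the polygon is unchanged by extension of $F$, and
\begin{equation}\label{eq:width}
\max_{\Delta(V)}v-\min_{\Delta(V)}v=\dim_{F(t)}V\otimes_{F[t]}F(t).
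\end{equation}

Fix a set $\Omega$ of representatives of $\kk^\times/q^\Z$. For $p\in\kk^\times$, let $V_v(p)$ be the generalized $p$-eigenspace of $t$ on $V_v$. Put $W_v=\bigoplus_{p\in\Omega}V_v(p)$.

\begin{Lemma}\label{lem:normal}
The space $W_v$ is finite-dimensional, and $V_v(p)$ is the localization of $V/V^{\geq n}$ at $t=p$ for $n\gg0$. There is a canonical decomposition
\[
V_v=W_v((z))\oplus Y_v
\]
into closed submodules, where $Y_v$ has an $F[[z]]$-lattice on which every nonzero element of $\kk[t]$ acts bijectively.
\end{Lemma}

\begin{proof}
Split each finite-dimensional $F[t]$-module $V^{\geq i}/V^{\geq n}$ into the part with eigenvalues in $\kk$ and the complementary primary part. These splittings are compatible with each other and with $z$. In the limit, they split $V_v$ and the closure of $V^{\geq0}$.

The eigenvalues of $t$ on $V^{\geq j}/V^{\geq j+1}$ are those for $j=0$, multiplied by $q^{-j}$. So finitely many orbits of $q^\Z$ occur, and each eigenvalue occurs for finitely many $j$. This gives the first assertion and identifies the first summand with $W_v((z))$. The second summand equals $\bigcap_{0\neq P\in\kk[t]}V_vP(t)$.
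\end{proof}

We define the \emph{constant length} and the \emph{multiplicity} of $V$ at $v$ by
\[
\ell_v^\circ=\dim_FW_v,\qquad m_v=\max_{p\in\kk^\times}\dim_F\ker(t-p\mid V_v).
\]
We have $m_v\leq\ell_v^\circ$, and $m_v=0$ if and only if $\ell_v^\circ=0$.

\subsection{Mixed areas}

The following is a quantum form of Bernstein's theorem.

\begin{Proposition}\label{prop:bernstein}
For holonomic right and left modules $V$ and $V'$, we have
\[
\dim_FV\otimes_{A_F}V'-\dim_F\Tor_1^{A_F}(V,V')=\MV(\Delta(V),\Delta(V')),
\]
and both dimensions are finite.
\end{Proposition}

\begin{proof}
By the long exact sequences and Lemma~\ref{lem:principal}, we may assume that $V=A_F/aA_F$ and $V'=A_F/A_Fb$. Let $\Delta,\Delta'$ be their polygons. The two spaces are the homology of
\[
C\colon\quad A_F\xrightarrow{u\mapsto(ub,\,au)}A_F\oplus A_F\xrightarrow{(u_1,u_2)\mapsto au_1-u_2b}A_F.
\]

Choose a complete unimodular fan whose rays include the inner normals of $\Delta$ and $\Delta'$. For integers $h=(h_v)$ indexed by the rays, put $\Pi=\{m\mid v(m)\geq-h_v\ \forall v\}$. Call $h$ ample if every ray is the inner normal of an edge of $\Pi$. In that case, let $C(h)$ be the subcomplex spanned by the monomials in $\Pi$, $\Pi+\Delta'$, $\Pi+\Delta$ and $\Pi+\Delta+\Delta'$, respectively. By Pick's formula, its Euler characteristic is $\MV(\Delta,\Delta')$.

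Suppose that $h'$ is ample and is obtained from $h$ by increasing one $h_v$ by $1$. Then $C(h')/C(h)$ is supported on the four $v$-faces. After rescaling $t$ in each term, it is a Koszul complex
\[
P_\lambda\to P_{\lambda+\ell'}\oplus P_{\lambda+\ell}\to P_{\lambda+\ell+\ell'},
\]
where $P_d$ is the space of polynomials of degree at most $d$. Its maps are multiplication by $a_0(t)$ and $b_0(q^{h_v}t)$. Here $a_0,b_0$ are fixed rescalings of the edge polynomials, of degrees $\ell,\ell'$ and with nonzero constant terms. For large $h_v$, the two polynomials are coprime, and the complex is exact.

Fix an ample $h^0$ with positive entries. For large $n$, we can pass from $nh^0$ to $(n+1)h^0$ by such steps. So $C(nh^0)\to C$ is a quasi-isomorphism.
\end{proof}

\subsection{Residues}

A pairing $\beta$ between a right and a left module is \emph{balanced} if $\beta(ad,b)=\beta(a,db)$ for all $d\in A_F$.

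\begin{Proposition}\label{prop:residue}
Let $V$ be simple. There are continuous, balanced, $F$-bilinear pairings $\beta_v\colon V_v\times V^\vee_v\to F$ with the following properties.
\begin{itemize}\itemsep=0pt
\item[$(1)$] No nonzero element of $V_v^\vee$ is orthogonal to $V_v$.
\item[$(2)$] We have $\sum_v\beta_v(a,b)=0$ for $a\in V$ and $b\in V^\vee$.
\end{itemize}
\end{Proposition}

\begin{proof}
For $u=\sum r_n(t)z^n\in F(t)((z))$, let $J_v(u)$ be the constant term of the expansion of $r_0$ at $t=0$, minus that of its expansion at $t=\infty$. Constant terms are invariant under $t\mapsto qt$, so $J_v(uu')=J_v(u'u)$. Moreover, $J_v$ vanishes on $\widehat A_v$.

Write $V=A_F/I$. Then $V^\vee=I^*/A_F$, where $I^*=\{b\in\Frac A_F\mid bI\subset A_F\}$. By flatness,
\[
V_v=\widehat A_v/I\widehat A_v,\qquad V_v^\vee=\widehat A_vI^*/\widehat A_v\subset F(t)((z))/\widehat A_v.
\]
So $\beta_v(a,b)=J_v(ab)=J_v(ba)$ is well defined, balanced and continuous.

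(1) If $b\notin\widehat A_v$, one of its coefficients has different expansions at $0$ and $\infty$. Then $J_v(ab)\neq0$ for some monomial $a$.

(2) We show that $\sum_vJ_v(d^{-1}d')=0$ for $d,d'\in A_F$. For each vertex $\sigma$ of $\Newt(d)$, expand $d^{-1}$ as a geometric series around its term at $\sigma$. Let $\tau_\sigma$ be the resulting constant term of $d^{-1}d'$. If the $v$-face of $\Newt(d)$ runs counterclockwise from $\sigma$ to $\sigma'$, these two expansions are the ones in $F((t))((z))$ and $F((t^{-1}))((z))$. Hence $J_v(d^{-1}d')=\tau_\sigma-\tau_{\sigma'}$, and the sum telescopes.
\end{proof}

\section{The generic fiber}\label{sec:fiber}

\subsection{Two distinguished directions}

Fix $f,g\in\cF^\times$ with $fg=qgf$. Since $f\notin\kk$, it is transcendental over $\kk$. Condition (2) of Theorem~\ref{thm:q} says that exactly two directions vanish on $f$.

\begin{Lemma}\label{lem:two}
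If $v(f)=0$, then $\varepsilon=v(g)$ is $\pm1$, and the leading term of $f$ is $\alpha t^\varepsilon$ with $\alpha\in\kk^\times$. Hence $\cF_v=\kk(f)((g^\varepsilon))$. If exactly two directions vanish on $f$, their signs $\varepsilon$ are opposite.
\end{Lemma}

\begin{proof}
The leading term $f_0(t)$ satisfies $f_0(t)=qf_0(q^{-\varepsilon}t)$. So $\varepsilon\neq0$, and $f_0$ has no zero or pole in $\kk^\times$. Thus $f_0=\alpha t^j$ with $j\varepsilon=1$. Then $\kk(f)$ maps onto the residue field, and $g^\varepsilon$ is a uniformizer.

Write $f=a^{-1}b$. For real linear forms $u$, put $\phi(u)=\min_{\Newt(b)}u-\min_{\Newt(a)}u$. The zero set of $\phi$ is a union of rational cones. If $v(f)=0$, the $v$-faces of the two polygons differ by the exponent of $t^\varepsilon$. So $\phi(u)=\varepsilon\,u(t)$ near $v$. Therefore $\phi$ changes sign at each of its zeros on the circle, and the sense of the change determines $\varepsilon$. Consecutive zeros have opposite senses.
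\end{proof}

Until the end of Section~\ref{sec:twist}, we assume condition (2). We denote the two directions by $v_\pm$, where $v_\pm(g)=\pm1$. Let $\tau_\pm\colon\cF_{v_\pm}\to\kk(f)$ take the coefficient of $g^0$.

\subsection{The module and its dual}

Put $K=\kk(c)$, which we identify with $\kk(f)$. We make $\cF$ a right $A_K$-module, and separately a left $A_K$-module, by
\[
d\cdot(a\otimes r(c))=r(f)\,d\,a,\qquad (a\otimes r(c))\cdot d=a\,d\,r(f).
\]

\begin{Lemma}\label{lem:fiber}
The right $A_K$-module $\cF$ has a unique simple submodule $V$. It is holonomic and satisfies $gV=V$. Its dual $V^\vee$ embeds in the left $A_K$-module $\cF$. The multiplication map $V\otimes_AV^\vee\to\cF$ is injective.
\end{Lemma}

\begin{proof}
Write $f=ab^{-1}$ with $a,b\in A$. The submodule generated by $1$ is a quotient of $A_K/(cb-a)A_K$. So it is holonomic and contains a simple module $V$. Any two nonzero right $A$-submodules of $\cF$ intersect nontrivially, which gives the uniqueness. Since $g$ normalizes $\kk(f)$, we get $gV=V$.

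The ring $E=\cF\otimes K$ is an Ore localization of $A_K$. We have
\[
V\otimes_{A_K}E=V\otimes_A\cF=\cF\simeq E/(f-c)E.
\]
Therefore
\[
E\otimes_{A_K}V^\vee\simeq\Ext^1_E(E/(f-c)E,E)=E/E(f-c)\simeq\cF.
\]
The resulting map $V^\vee\to\cF$ is nonzero, and it is injective because $V^\vee$ is simple. Finally, $V$ is flat over $A$, so $V\otimes_AV^\vee\subset V\otimes_A\cF=\cF$.
\end{proof}

We call $V$ the \emph{generic fiber} of $f$, and we fix an embedding $V^\vee\subset\cF$. The symbols $\Delta$, $\ell_v$, $\ell_v^\circ$, $m_v$, $W_v$, $Y_v$ now refer to $V$. For $V^\vee$, we write $W'_v$, $Y'_v$.

\begin{Lemma}\label{lem:moving}
If $v\neq v_\pm$, then $Y_v=Y'_v=0$. If $v=v_\pm$, the inclusions of $V$ and $V^\vee$ in $\cF$ induce isomorphisms $Y_v\simeq\cF_v\simeq Y_v'$. Consequently, $\dim W'_v=\ell_v^\circ$, and $\ell_v-\ell_v^\circ$ is $1$ for $v=v_\pm$ and $0$ otherwise.
\end{Lemma}

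\begin{proof}
Assume that $Y_v\neq0$. Let $\ord$ be the $z$-adic order given by the lattice in Lemma~\ref{lem:normal}. Then $Y_v$ is a module over $\cF_v=\kk(t)((z))$, and
\[
\ord(\xi d)=\ord(\xi)+v(d),\qquad \ord(r(c)\xi)=\ord(\xi)\quad(r\neq0).
\]
The map $V\to Y_v$ extends to a $K$-linear map $V\otimes_A\cF=\cF\to Y_v$, $d\mapsto\xi_0d$. It has dense image, so $\xi_0\neq0$. From $r(c)\xi_0=\xi_0r(f)$, we see that $v$ is trivial on $\kk(f)$. Thus $v=v_\pm$. The subspace $\xi_0\cF_v$ is complete and dense, so it equals $Y_v$.

Conversely, let $v=v_\pm$. Then $\cF_v$ is a module over $K[t^{\pm1}]((z))$. By Lemma~\ref{lem:two}, it has dimension one over $K((z))$. The inclusion of $V$ extends to a nonzero continuous map $V_v\to\cF_v$. This map kills $W_v((z))$, because $\cF_v$ has no $\kk[t]$-torsion. Hence $Y_v\neq0$.

The same argument applies to $V^\vee$, and $\Delta(V^\vee)=\Delta$.
\end{proof}

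\subsection{The area inequality}

\begin{Theorem}\label{thm:key}
We have $2\Area\Delta\leq\sum_vm_v\ell_v^\circ$.
\end{Theorem}

\begin{proof}
Put $N=V\otimes_AV^\vee\subset\cF$. It is a module over the domain $K\otimes K$, whose factors act by left and right multiplication. Let $F=\kk(c,c')$ be the fraction field of $K\otimes K$. Extend the scalars of $V$ to $F$ through $c$, and those of $V^\vee$ through $c'$. Proposition~\ref{prop:bernstein} gives
\begin{equation}\label{eq:rank}
\rk_{K\otimes K}N\geq\MV(\Delta,\Delta)=2\Area\Delta.
\end{equation}

(i) We first map $N$ to a free module. For $a\in V$ and $b\in V^\vee$, let $\sum a_nz^n$ and $\sum z^nb_n$ be their first components in Lemma~\ref{lem:normal}, where $a_n\in W_v$ and $b_n\in W'_v$. The finite sum
\[
\rho_v(a\otimes b)=\sum_na_n\otimes b_{-n}\ \in\ W_v\otimes_{\kk[t]}W_v'
\]
is balanced for $t$ and $z$. So it defines a $K\otimes K$-linear map on $N$.

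The Jordan forms of $t$ on $W_v$ and $W'_v$ have entries in $\kk$. Hence the target is free over $K\otimes K$. Its rank is $\sum\min(i,j)$, summed over the pairs of Jordan blocks of $W_v$ and $W'_v$ with the same eigenvalue, where $i,j$ are their sizes. This is at most $m_v\dim W'_v=m_v\ell_v^\circ$. By \eqref{eq:rank}, it suffices to show that $N_0=\bigcap_v\ker\rho_v$ is a torsion module.

Left multiplication by $g$ is an $A$-linear, $K$-semilinear automorphism of $V$. It extends to $V_v$ and preserves $W_v$ and $Y_v$. So $\rho_v(gu)=(g\otimes1)\rho_v(u)$, and $gN_0=N_0$.

(ii) Next, we decompose the pairings $\beta_v$. An element killed by a nonzero polynomial in $\kk[t]$ is orthogonal to every subspace on which this polynomial acts bijectively. Thus $W_vz^n$ is orthogonal to $Y'_v$, and to $z^{n'}W'_v$ when $n+n'\neq0$. Likewise, $Y_v$ is orthogonal to $z^nW'_v$. By continuity, $\beta_v(a,b)$ is the sum of a linear function of $\rho_v(a\otimes b)$ and the pairing of the components in $Y_v$ and $Y'_v$.

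Let $v=v_\pm$, and identify $Y_v$ and $Y'_v$ with $\cF_v$. Their pairing is balanced for $t$ and $z$, hence for $\kk(t)$, and by continuity for $\cF_v$. So it has the form $(a,b)\mapsto\theta(ab)$, where $\theta\colon\cF_v\to K$ is continuous. Bilinearity over $K$ means that
\[
\theta(r(f)d)=r(c)\theta(d)=\theta(d\,r(f)).
\]
Since $fg^n=q^ng^nf$, the map $\theta$ vanishes on $g^n\kk(f)$ for $n\neq0$. Therefore $\theta=\lambda_\pm\tau_\pm$ for some $\lambda_\pm\in K$. We have $\lambda_\pm\neq0$ by Proposition~\ref{prop:residue}\,(1). Proposition~\ref{prop:residue}\,(2) now gives
\begin{equation}\label{eq:residue}
\lambda_+\tau_+(u)+\lambda_-\tau_-(u)=0,\qquad u\in N_0.
\end{equation}

(iii) Take $u\in N_0$, and write its expansions at $v_+$ and $v_-$ as
\[
\sum_{n\geq n_0}g^nu_n^+(f),\qquad \sum_{n\leq n_1}g^nu_n^-(f).
\]
Applying \eqref{eq:residue} to $g^{-n}u\in N_0$, we obtain $\lambda_+u_n^++\lambda_-u_n^-=0$ for every $n$. So the first expansion is finite. Then $u$ is killed by the nonzero element $\prod_{n=n_0}^{n_1}(c-q^nc')$ of $K\otimes K$.
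\end{proof}

\section{Twist automorphisms of the quantum skew field}\label{sec:twist}

Every seed generates a copy of $A$ inside $\cF$. Directions do not depend on the seed. So Section~\ref{sec:fiber} applies to the fixed pair $(f,g)$ in every seed. A variation map changes $\Delta$ by an element of $\mathrm{SL}_2(\Z)$. We now describe the effect of mutations.

\subsection{Change of seeds}\label{sec:change}

Fix a direction $v$, and give $t^iz^n$ the coordinates $(i,n)$. After a translation,
\[
\Delta=\{(i,n)\mid0\leq n\leq w,\ L(n)\leq i\leq R(n)\}.
\]

\begin{Proposition}\label{prop:mutation}
Assume that $w>0$.
\begin{itemize}\itemsep=0pt
\item[$(1)$] For some $r\in\kk(t)^\times$, the polygon in the seed $(t,z\,r(t))$ is obtained by replacing $R(n)$ with $R(n)+n-m_v$.
\item[$(2)$] If $m_v+m_{-v}>w$, another choice of $r$ replaces $R(n)$ with $R(n)+w-m_v-m_{-v}$.
\end{itemize}
\end{Proposition}

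\begin{proof}
By \eqref{eq:width}, the simple module $V$ embeds in the $w$-dimensional $K(t)$-space $M=V\otimes_{K[t]}K(t)$. We first recover $\ell_v^\circ$ and $m_{\pm v}$ from $M$. A subscript $p$ will denote localization at $t=p\in\kk^\times$.

Choose $V_0$ of rank $w$. Two $K[t^{\pm1}]$-lattices in $M$ agree at all but finitely many points. Hence $(V_0z^j)_p$ takes a constant value $\Lambda_\pm(p)$ for $\pm j\gg0$, and any other lattice in place of $V_0$ gives the same value. Moreover, $\Lambda_\pm(p)z=\Lambda_\pm(q^{-1}p)$.

Consider the elements of $V$ which lie in $\Lambda_+(p')+\Lambda_-(p')$ for all $p'\in pq^\Z$. They form a submodule. For almost all $p'\in pq^\Z$, the lattice $(V_0)_{p'}$ is one of the $\Lambda_\pm(p')$. So this submodule contains a nonzero polynomial multiple of $V_0$, and it equals $V$. Thus $V_p=\Lambda_+(p)+\Lambda_-(p)$. By Lemma~\ref{lem:normal}, the generalized $p$-eigenspace of $t$ on $V_{\pm v}$ is $V_p/\Lambda_\pm(p)$.

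Choose a basis $b_1,\dots,b_w$ of $\Lambda_-(p)$ such that the $b_j(t-p)^{e_j(p)}$ form a basis of $\Lambda_+(p)$, where $e_j(p)\in\Z$. We obtain
\begin{equation}\label{eq:divisors}
\ell_v^\circ=\sum_{p\in\Omega}\sum_{j=1}^w[e_j(p)]_+,\qquad m_{\pm v}=\max_p\#\{j\mid\pm e_j(p)>0\}.
\end{equation}

Now put $z'=z\,r(t)$, and let $V'$ be the generic fiber in the seed $(t,z')$. The subspaces $V\kk(t)$ and $V'\kk(t)$ of $\cF$ are simple modules over $\kk(t)[z^{\pm1}]\otimes K$. They intersect nontrivially, so they are equal. Thus $M$ is unchanged, and $V\cap V'\neq0$. For $j>0$, we have
\begin{equation}\label{eq:powers}
z'^{\,j}=z^j\prod_{i=0}^{j-1}r(q^it),\qquad z'^{\,-j}=z^{-j}\prod_{i=-j}^{-1}r(q^it)^{-1}.
\end{equation}
Hence every $e_j(p)$ increases by $\sum_{i\in\Z}\ord_{q^ip}r$. The valuation $v$ is unchanged, and so is $\ell_v-\ell_v^\circ$, by Lemma~\ref{lem:moving}.

Next we find the two sides of the new polygon, assuming $r(0)\neq0,\infty$. Apply Lemma~\ref{lem:principal} in both seeds to a nonzero element of $V\cap V'$. Let $a=\sum_{n=0}^wz^na_n(t)$ generate its annihilator. Then $\Newt(a)$ is the sum of $\Delta$ and a horizontal segment. So $L$ and $R$ are determined, up to additive constants, by the numbers $\ord_0a_n$ and $\deg a_n$, respectively. By \eqref{eq:powers}, the new functions are $L(n)$ and $R(n)-n\deg r$, up to additive constants. The new polygon is then determined by its bottom length $\ell_v$.

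(1) Take $r=(t-p)^{-1}$, where $p$ attains $m_v$ in \eqref{eq:divisors}. Then $\ell_v$ decreases by $m_v$.

(2) Let $p'$ attain $m_{-v}$. Since $m_v+m_{-v}>w$, we have $p'\notin pq^\Z$. Take $r=(t-p')/(t-p)$. Then $\deg r=0$, and $\ell_v$ changes by $-m_v+(w-m_{-v})$.
\end{proof}

\subsection{Reduction to a segment}\label{sec:reduction}

\begin{Proposition}\label{prop:segment}
There is $\psi\in\Tw$ such that the polygon in the seed $(\psi(x),\psi(y))$ lies on a horizontal line.
\end{Proposition}

\begin{proof}
Let $w_1,w_2$ be the horizontal and vertical widths of $\Delta$. Among the seeds given by $\Tw$, choose one that minimizes $(w_1+w_2,\Area\Delta)$ lexicographically. Since rotation by a right angle is a variation map, it suffices to derive a contradiction from $w_1,w_2>0$.

Place $\Delta$ in $[0,w_1]\times[0,w_2]$. Label the sides of this rectangle, and their inner normals, by $\mathrm{S},\mathrm{E},\mathrm{N},\mathrm{W}$. For each corner, let $\nu$ be its $\ell^1$-distance from $\Delta$. For example, $\nu_{\mathrm{SW}}=\min_\Delta(i+n)$. Put
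\[
B_{\mathrm S}=\max(m_{\mathrm S},\nu_{\mathrm{SW}},\nu_{\mathrm{SE}}),
\]
and define $B_{\mathrm E},B_{\mathrm N},B_{\mathrm W}$ similarly.

(i) We claim that $B_{\mathrm S}+B_{\mathrm N}\leq w_2$. The changes of seeds below preserve $w_2$, so they cannot decrease the horizontal width.
\begin{itemize}\itemsep=0pt
\item Proposition~\ref{prop:mutation}\,(2) gives $m_{\mathrm S}+m_{\mathrm N}\leq w_2$.
\item Proposition~\ref{prop:mutation}\,(1) produces the horizontal width $w_1+w_2-\nu_{\mathrm{NE}}-m_{\mathrm S}$. Followed by the shear $i\mapsto i-n$, it produces $w_1+w_2-\nu_{\mathrm{NW}}-m_{\mathrm S}$. So $m_{\mathrm S}+\nu\leq w_2$ for both upper corners. A half-turn gives the same for $m_{\mathrm N}$ and the lower corners.
\item The shears $i\mapsto i\pm n$ produce the widths $w_1+w_2-\nu-\nu'$ for the two pairs of opposite corners. So $\nu+\nu'\leq w_2$ for these pairs.
\item Since $\Delta$ meets both vertical sides, we have $\nu_{\mathrm{SW}}+\nu_{\mathrm{NW}}\leq w_2$ and $\nu_{\mathrm{SE}}+\nu_{\mathrm{NE}}\leq w_2$.
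\end{itemize}
This proves the claim. By rotation, $B_{\mathrm W}+B_{\mathrm E}\leq w_1$.

(ii) Choose $o=(o_1,o_2)$ with $B_{\mathrm W}\leq o_1\leq w_1-B_{\mathrm E}$ and $B_{\mathrm S}\leq o_2\leq w_2-B_{\mathrm N}$. For each direction $u$, put $h_u=u(o)-\min_\Delta u$. Then $h_u\geq m_u$ for the four axis directions. For all other directions, we claim that $h_u\geq\ell_u$.

By rotation, we may assume that $u=(u_1,u_2)$ with $u_1,u_2\geq1$. Put $\nu=\nu_{\mathrm{SW}}$, and take $(i_0,n_0)\in\Delta$ with $i_0+n_0=\nu$. Since $o_1,o_2\geq\nu$, we have
\[
h_u\geq u_1(o_1-i_0)+u_2(o_2-n_0)\geq o_1+o_2-\nu\geq\nu.
\]
The $u$-face lies in the positive quadrant, on a line $u=\kappa$ with $\kappa\leq\max(u_1,u_2)\nu$. Its lattice length is at most $\kappa/(u_1u_2)\leq\nu$. This proves the claim.

(iii) We now have $h_u\geq m_u\geq0$ for all $u$. Decomposing $\Delta$ into triangles with apex $o$ gives $2\Area\Delta=\sum h_u\ell_u$. By Theorem~\ref{thm:key} and Lemma~\ref{lem:moving},
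\[
2\Area\Delta\leq\sum_uh_u\ell_u^\circ=2\Area\Delta-h_{v_+}-h_{v_-}.
\]
Hence $h_{v_\pm}=0$. Since $\ell_{v_\pm}\geq1$, step (ii) shows that $v_\pm$ are axis directions. They are not opposite, because $w_1,w_2>0$. So we may assume that they are $\mathrm W$ and $\mathrm S$.

Then $o=(0,0)$ and $B_{\mathrm W}=B_{\mathrm S}=0$. It follows that $\Delta$ contains the whole sides $\mathrm W$ and $\mathrm S$, and that $\ell^\circ_{v_\pm}=0$. So both sides have length $1$, and $\Delta$ is the unit square or the unit triangle.

Let $u$ be the inner normal of a third edge. Then $\ell_u=\ell_u^\circ=m_u=1$, and the width of $\Delta$ for $u$ is $1$. Proposition~\ref{prop:mutation}\,(1) turns the square into a unimodular triangle, and the triangle into a primitive segment. After a variation map, either outcome contradicts the minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:q}]
Clearly, (3) implies (1). Lemma~\ref{lem:directions}, applied to the seed $(f,g)$, shows that (1) implies (2).

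Assume (2). By Proposition~\ref{prop:segment}, we may assume that $\Delta$ is horizontal in the seed $(x,y)$. Then $V\simeq A_K/P(x)A_K$ with $P$ irreducible, by \eqref{eq:width} and Lemma~\ref{lem:principal}. Since $V\subset\cF$ has no $\kk[x]$-torsion, $P$ has no root in $\kk$. So, for $v=(0,1)$, we have $\ell_v^\circ=0$ and $\ell_v=\deg P$. Lemma~\ref{lem:moving} gives $P=x-r(c)$.

Thus $ex=r(f)e$ for some $0\neq e\in V$. After conjugating $(f,g)$ by $e$, we may assume that $f$ commutes with $x$. Expansion in $\kk(x)((y))$ shows that the centralizer of $x$ is $\kk(x)$. So $f\in\kk(x)$, and Lemma~\ref{lem:two} gives $f=\alpha x^\varepsilon$ with $\varepsilon=\pm1$. Then $y^{-\varepsilon}g$ commutes with $x$. Hence $(f,g)=(\alpha x^\varepsilon,y^\varepsilon r_1(x))$ for some $r_1\in\kk(x)^\times$. This pair is the image of $(x,y)$ under a twist automorphism.
\end{proof}

\section{The first Weyl skew field}\label{sec:weyl}

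In this section, $\kk$ has characteristic zero, $A$ is the Weyl algebra, and $\cD=\Frac A$. The facts in the first paragraph of Section~\ref{sec:tori} hold for $A_F$ \cite{MR}. A seed is a generating pair $(x,\partial)$ with $[\partial,x]=1$. We fix one seed $(f,g)$, and we change the seed $(x,\partial)$ by the maps \eqref{eq:elementary}.

\subsection{Preliminaries on connections}

Over an algebraically closed field $F\supset\kk$, we use the following results \cite{Ar,Ka1,Ma}.
\begin{itemize}
\item[(C1)] (Levelt--Turrittin.) Let $E$ be a connection over $F((s))$. After adjoining a root $s^{1/n}$, it is a sum of blocks on which $s\partial_s$ acts as $s\frac{d}{ds}+Q$ plus a constant nilpotent matrix, where $Q\in F[s^{-1/n}]$. We call these $Q$ the \emph{exponents}. Their pole orders are the \emph{slopes}, and $\irr E$ is the sum of the slopes. An irreducible $E$ is determined by one exponent, and its exponents are the $\rk E$ Galois conjugates of that one. There are no extensions between non-isomorphic irreducible connections. We put
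\[
\delta(E)=\rk E+\irr E-\dim E^\nabla.
\]
\item[(C2)] (Euler--Poincar\'e formula.) Let $M$ be a connection over $F(x)$, with completions $M_b$ and minimal extension $M_{!*}$ to $\PP^1$. The de Rham cohomology satisfies
\[
\chi(\PP^1,M_{!*})=2\rk M-\sum_b\delta(M_b).
\]
\item[(C3)] The Fourier transform of $M_{!*}|_{\mathbb A^1}$ has generic rank
\[
\sum_{b\neq\infty}\delta(M_b)+\eta,\qquad \eta=\sum_{\text{slopes }\sigma\text{ of }M_\infty}[\sigma-1]_+.
\]
\item[(C4)] (Stationary phase.) Suppose that $M_\infty$ is a sum of $r$ copies of the connection $x^\lambda$, $\lambda\notin\Z$. Then the Fourier transform is singular only at $0$ and $\infty$, and its slopes at $\infty$ are at most $1$. At $0$, it is the sum of $r$ copies of $x^{\lambda'}$ and a trivial connection, where $\lambda'=\pm\lambda$.
\end{itemize}

\subsection{The generic fiber}

Lemma~\ref{lem:fiber} holds with the same proof, except that we only claim $gV\subset V$. To see this, note that $\xi\mapsto g\xi$ is an $A_K$-linear map $V\to\cD/V$, since $[g,r(f)]=r'(f)$. The source is torsion-free over $A$ and the target is torsion. So the map is not injective, and it vanishes because $V$ is simple.

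Put $M=K(x)\otimes_{K[x]}V^\vee$ and $r=\rk M$. We assume that $r>0$. Then $V^\vee$ is the minimal extension of the irreducible connection $M$.

Write $V=A_K/I$ and $V^\vee=I^*/A_K$ as before. For $a\in V$ and $b\in V^\vee$, let $\langle b,a\rangle\in K(x)$ be the coefficient of $\partial^{-1}$ in $ba\in K(x)((\partial^{-1}))$. This is the usual horizontal pairing, which identifies $V\otimes_{K[x]}K(x)$ with $M^*$.

A closed point of $\PP^1_K$ is \emph{constant} if it lies in $\PP^1(\kk)$, and \emph{moving} otherwise. Our \emph{places} are the constant points, together with one place $*$ that collects the moving points.

Let $p$ be a constant point, with local coordinate $s$. By (C1) and Galois descent,
\begin{equation}\label{eq:split}
M_p=\big(C_p\otimes_{\kk((s))}K((s))\big)\oplus Y'_p.
\end{equation}
Here $C_p$ is a connection over $\kk((s))$, and every exponent of $Y'_p$ has a coefficient outside $\kk$. Let $Y_p$ be the summand of $M_p^*$ dual to $Y'_p$. The pairing $\beta_p(a,b)=\Res_p\langle b,a\rangle dx$ is balanced, continuous and nondegenerate.

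For the place $*$, put $\cO=\kk(x)\otimes K$ and $\cE=\cO((\partial^{-1}))$. The microlocalizations
\[
Y_*=V\otimes_{A_K}\cE=\cE/I\cE,\qquad Y'_*=\cE\otimes_{A_K}V^\vee=\cE I^*/\cE
\]
are separated and complete for their good filtrations. They vanish if $M$ has no moving singular point. Let $\beta_*(a,b)$ be the sum of the residues of $\langle b,a\rangle dx$ at the moving points. As a function of $ba$, this is a trace on $K(x)((\partial^{-1}))$ which vanishes on $\cE$. So, as in Proposition~\ref{prop:residue}, it extends to a continuous balanced pairing on $Y_*\times Y'_*$. No nonzero $b\in Y'_*$ is orthogonal to $Y_*$, as one sees from the highest coefficient of $b$ outside $\cO$.

The residue theorem gives
\begin{equation}\label{eq:resW}
\beta_*(a,b)+\sum_{p\in\PP^1(\kk)}\beta_p(a,b)=0,\qquad a\in V\kk(x),\quad b\in\kk(x)V^\vee.
\end{equation}

Let $v_g=-\deg_g$ be the valuation given by $\cD\subset\widehat\cD=\kk(f)((g^{-1}))$.

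\begin{Lemma}\label{lem:movingW}
The modules $Y$ and $Y'$ vanish at all places but one. At that place, the inclusions of $V$ and $V^\vee$ in $\cD$ identify both with $\widehat\cD$.
\end{Lemma}

\begin{proof}
First, a nontrivial real valuation $v$ of $\cD$ that is trivial on $\kk(f)$ is a multiple of $v_g$. Indeed, $v([d,f])\geq v(d)$. Iterating this gives $v(d)\leq0$ for $0\neq d\in\kk(f)[g]$. If $v(g)=0$, then $v$ is trivial. So $v(g)<0$, and $v=v(g)\deg_g$.

We treat $Y'$, since $Y$ is symmetric. Consider a block of $Y'_p$, after extending the constants and ramifying. Write its exponent as
\[
Q=Q_0+\gamma s^{-j/n}+(\text{less singular terms}),
\]
where $Q_0\in\kk[s^{-1/n}]$ and $\gamma\notin\kk$. The operator $T=s^{j/n}(s\partial_s-Q_0)$ preserves the $s$-adic filtration of the block. On each graded piece, its only eigenvalue lies in $\gamma+\mathbb Q$, so it is transcendental over $\kk$.

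Every nonzero differential operator $d$ over $\kk((s^{1/n}))$ has the form $\sum_{i\geq i_0}s^{i/n}P_i(T)$, with $P_i\in\kk[T]$ and $P_{i_0}\neq0$. So $d$ acts bijectively on the block and adds $i_0/n$ to every order. Thus the block is a left $\cD$-module, and
\begin{equation}\label{eq:ord}
\ord(d\xi)=v(d)+\ord(\xi)
\end{equation}
for a valuation $v$ with $v(s)=1$. The image of $V^\vee$ in the block is nonzero. As in Lemma~\ref{lem:moving}, it follows that $v$ is trivial on $\kk(f)$. Hence $v$ is the same multiple of $v_g$ for all blocks, and \eqref{eq:ord} holds on $Y'_p$.

On $Y'_*$, which is a module over $\kk(x)((\partial^{-1}))$, equation \eqref{eq:ord} holds with $v=-\deg_\partial$. At every place, the image of $V^\vee$ generates a dense $\cD$-submodule of $Y'$. So, if $Y'\neq0$, the proof of Lemma~\ref{lem:moving} shows that $v$ is a multiple of $v_g$ and that $Y'\simeq\widehat\cD$. This determines the place. It is $*$ if $v_g$ is trivial on $\kk(x)$, and the center $p$ of $v_g$ on $\kk(x)$ otherwise.

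Conversely, at this place, $\widehat\cD$ is a left module over $\cE$ or over $K((s))[\partial]$, respectively. The inclusion of $V^\vee$ extends to a nonzero map from $Y'_*$ or from $M_p$. In the second case, the map kills $C_p$, because nonzero elements of the simple ring $\kk((s))[\partial]$ act injectively on $\widehat\cD$. Hence $Y'\neq0$.
\end{proof}

Let $F$ be an algebraic closure of $\kk(c,c')$. Let $M(c)$ and $M(c')$ be the two extensions of $M$ to $F(x)$, and put $H=M(c)^*\otimes_{F(x)} M(c')$. Let $\delta_*$ be the sum of the $\delta(M_b)$ over the moving geometric points $b$.

\begin{Proposition}\label{prop:key}
We have $H^1(\PP^1,H_{!*})=0$. Consequently,
\[
2r\delta_*+\sum_{p\in\PP^1(\kk)}\delta(H_p)\leq2r^2.
\]
\end{Proposition}

\begin{proof}
Put $N=V\kk(x)\otimes_{\kk(x)[\partial]}\kk(x)V^\vee$. By flatness, it embeds in $\cD$. For a constant point $p$ and a horizontal endomorphism $\varphi$ of $C_p$, define
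\[
\rho_{p,\varphi}\colon N\to K\otimes K,\qquad a\otimes b\mapsto\Res_p\langle\varphi b^\circ,a^\circ\rangle dx.
\]
Here $a^\circ,b^\circ$ are the first components for \eqref{eq:split} and its dual, and the pairing is computed in $(K\otimes K)((s))$. Let $N_0$ be the common kernel of these maps.

Left multiplication by $g$ extends to $M_p^*$ as a derivation over $\partial_c$ which commutes with the connection. There are no horizontal maps between the two summands, so it preserves them. On the first summand, it differs from $\partial_c$ by an element of $\End(C_p^*)\otimes K$. Hence $gN_0\subset N_0$.

At the place of Lemma~\ref{lem:movingW}, the pairing of $Y$ and $Y'$ has the form $\theta(ab)$. As in Theorem~\ref{thm:key}, the map $\theta\colon\widehat\cD\to K$ is nonzero, continuous and $\kk(f)$-linear on both sides. Since $[g^n,f]=ng^{n-1}$, it is a nonzero multiple of the coefficient of $g^{-1}$. The other terms of \eqref{eq:resW} are obtained from the $\rho_{p,\mathrm{id}}$ by setting $c'=c$. So the coefficient of $g^{-1}$ vanishes on $N_0$.

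Applying this to $g^nu$ for all $n\geq0$, we see that every $u\in N_0$ lies in $\kk(f)[g]$. So $u$ is killed by a power of $c-c'$. Therefore the $\rho_{p,\varphi}$ have no common kernel on $N_F=N\otimes_{K\otimes K}F$.

The moving singular points of $M(c)$ are distinct from those of $M(c')$. So, away from the constant points, $H_{!*}$ is the tensor product of the two minimal extensions. This gives
\[
N_F=\varinjlim_S H^1(\PP^1\setminus S,H_{!*}),
\]
where $S$ runs over the finite sets of constant points. The restriction from $H^1(\PP^1,H_{!*})$ to $N_F$ is injective, because modules supported at points have no $H^0$. Its image vanishes in every $H^1(H_p)$, because a minimal extension has no $H^1$ on a formal disc. Each $\rho_{p,\varphi}$ factors through $H^1(H_p)$. Thus $H^1(\PP^1,H_{!*})=0$.

It follows that $\chi(\PP^1,H_{!*})\geq0$. The moving points contribute $2r\delta_*$ to the sum in (C2), which gives the inequality.
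\end{proof}

\subsection{Reduction of the rank}\label{sec:katz}

In this subsection, tensor products of formal connections are taken over their field of Laurent series.

\begin{Lemma}\label{lem:choice}
There are irreducible connections $E_p$ over $\kk((s))$, trivial for almost all constant points $p$, such that the numbers $\kappa_p=\delta(E_p^*\otimes M_p)/\rk E_p$ satisfy one of the following conditions.
\begin{itemize}\itemsep=0pt
\item[$(a)$] We have $\delta_*+\sum\kappa_p<2r$.
\item[$(b)$] We have $\delta_*=0$ and $\sum\kappa_p=2r$. At some point $p$, we have $Y'_p\neq0$ and $\Hom(E_p,M_p)=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
At each $p$, choose a composition factor $E$ of $M(c)_p$ which minimizes
\[
\kappa_p'=\delta(E^*\otimes M(c')_p)/\rk E.
\]
Since $\delta$ is superadditive in exact sequences, $\delta(H_p)\geq r\kappa'_p$. So $2\delta_*+\sum\kappa'_p\leq2r$ by Proposition~\ref{prop:key}.

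If the exponent of $E$ has its coefficients in $\kk$, take $E_p=E$. Then $\kappa_p=\kappa'_p$. Otherwise, $\Hom(E,M(c')_p)=0$. In this case, specialize the coefficients at a general $\kk$-point of the algebra they generate. This gives an irreducible $E_p$ of the same rank. The pole orders of the differences of exponents do not increase. So $\kappa_p\leq\kappa'_p$, with strict inequality if $\Hom(E_p,M_p)\neq0$.

Suppose that no such choice satisfies $(a)$. Then $\delta_*=0$, and all the inequalities above are equalities. In particular, every composition factor is a minimizer. Since $\delta_*=0$, the place in Lemma~\ref{lem:movingW} is a constant point $p$. Choosing a factor of $Y'_p$ there gives $(b)$.
\end{proof}

\begin{Proposition}\label{prop:rank}
If $r>0$, a sequence of the changes of seeds \eqref{eq:elementary} decreases $r$.
\end{Proposition}

\begin{proof}
The first two changes preserve the ring $\kk(x)[\partial]$, and hence the module $\kk(x)V^\vee$. They tensor $M$ with a connection of rank one over $\kk(x)$, or change the coordinate. The third preserves $A$ and $V^\vee$, and it acts as the Fourier transform. Take the $E_p$ from Lemma~\ref{lem:choice}. The numbers $\kappa_p$ are unchanged when we twist $M$ and the $E_p$ together.

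(i) We begin with a local estimate. Move a point to $\infty$. By a polynomial twist, remove the nonconstant integral powers from the exponent of $E=E_\infty$. Let $\eta$ be as in (C3). We claim that $\kappa_\infty\geq r+\eta$ if $\rk E>1$, and that $\kappa_\infty>r+\eta$ at the point in $(b)$.

Assume that $\rk E>1$. Then the slope of $E$ is $\sigma=j/n$ in lowest terms, where $2\leq n\leq\rk E$. Put $h=0$ if $\Hom(E,M_\infty)=0$, and $h=1$ otherwise. For a composition factor $E'$ of $M_\infty$, of slope $\sigma'$, define
\[
\iota(E')=\frac{\irr(E^*\otimes E')-\dim\Hom(E,E')}{\rk E\,\rk E'}.
\]
Then $\kappa_\infty\geq r+\sum_{E'}\iota(E')\rk E'$. If $\sigma'\neq\sigma$, then $\iota(E')=\max(\sigma,\sigma')>[\sigma'-1]_+$. The exponents of $E$ are equally distributed among $n$ different leading terms. So, for every $E'$,
\begin{equation}\label{eq:iota}
\iota(E')\geq\frac{j(n-1)-h}{n^2}=\sigma-\frac{j+h}{n^2}\geq0.
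\end{equation}
In particular, $\kappa_p\geq r$ whenever $\rk E_p>1$. We need the full claim only in case $(a)$ and at the point in $(b)$. There we have $\kappa_\infty<2r$, or $\kappa_\infty\leq2r$ and $h=0$. In both situations, \eqref{eq:iota} gives $j(n-1)\leq n^2$. Since $j$ is prime to $n$, we get $j<n^2$. Hence $\iota(E')\geq[\sigma-1]_+$, with strict inequality if $h=0$. This proves what we need when $\rk E>1$.

Now assume that $\rk E=1$ at the point in $(b)$. Then $\kappa_\infty=r+\irr M_\infty$, which exceeds $r+\eta$ unless $\irr M_\infty=0$. In that case, the exponents of $Y'_\infty$ have slope zero, and the proof of Lemma~\ref{lem:movingW} gives $v_g(s\partial_s)=0$. This contradicts $[s\partial_s,s]=s$, because $v_g([d,d'])>v_g(d)+v_g(d')$ for all nonzero $d,d'$.

(ii) Suppose that $(b)$ holds, or that $(a)$ holds and some $E_p$ has rank greater than one. Move the corresponding point to $\infty$. By (i),
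\[
\delta_*+\sum_{p\neq\infty}\kappa_p+\eta<r.
\]
So $\kappa_p<r$, and hence $\rk E_p=1$, at all finite points. Make these $E_p$ trivial by twisting with a rational function that vanishes at $\infty$. This does not change $\eta$. By (C3), the Fourier transform has rank less than $r$.

(iii) Suppose that $(a)$ holds and all $E_p$ have rank one. Move a nonsingular constant point to $\infty$, and make the finite $E_p$ trivial as in (ii). Then $M_\infty$ is a sum of $r$ copies of $x^\lambda$ for some $\lambda\in\kk$. Put $\widehat r=\delta_*+\sum\kappa_p<2r$.

If $\lambda\in\Z$, then $\chi(\PP^1,M_{!*})=2r-\widehat r>0$. So $M$ or $M^*$ has a horizontal section, and $M$ is trivial by irreducibility. Then $V^\vee=K[x]$, which is impossible because $V^\vee$ is torsion-free over $A$.

Hence $\lambda\notin\Z$. The Fourier transform has rank $\widehat r$ and is described by (C4). After we twist it by $x^{-\lambda'}$, its invariant $\delta$ at $0$ equals $\widehat r-r$. By (C3), a second Fourier transform has rank $\widehat r-r<r$.
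\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Let $(f,g)$ be the image of $(x,\partial)$ under an automorphism. By Proposition~\ref{prop:rank}, we may assume that $r=0$. Then
\[
V^\vee\simeq A_K/A_KP(x)=\bigoplus_{n\geq0}\partial^nL,\qquad L=K[x]/P,
\]
for an irreducible polynomial $P$. As $V^\vee$ is torsion-free over $A$, the field $L$ contains $\kk(x)$. So $V^\vee$ is free of rank $[L:\kk(x)]$ over $\kk(x)[\partial]$. Since $V^\vee\subset\cD$, this rank is one. Therefore the generator $e\in V^\vee$ satisfies $ef\in\kk(x)e$.

After conjugating by $e$, we have $f\in\kk(x)$. Expansion in $\partial^{-1}$ shows that the centralizer of $x$ is $\kk(x)$, and likewise that of $f$ is $\kk(f)$. So $\kk(f)=\kk(x)$, and $f=\gamma(x)$ for some $\gamma\in\mathrm{PGL}_2(\kk)$. Finally, $g-\gamma'(x)^{-1}\partial$ commutes with $f$, so it lies in $\kk(f)$. Thus $(f,g)$ is obtained from $(x,\partial)$ by the first two maps in \eqref{eq:elementary}.
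\end{proof}

\section{Examples}\label{sec:examples}

\begin{Example}
In $\cF$, take $f=y(1+x)$ and $g=x^{-1}$. The generic fiber is $A_K/(c-f)A_K$. Its polygon is the triangle with vertices $(0,0)$, $(0,1)$, $(1,1)$. The two edges at the origin have inner normals $v_\pm$. The top edge has $\ell^\circ=m=1$, so equality holds in Theorem~\ref{thm:key}. The mutation at this edge collapses the triangle to a segment.
\end{Example}

\begin{Example}
The elements
\[
f=(x-x^{-1})(y^{-1}-y)^{-1},\qquad g=(xy-x^{-1}y^{-1})(y^{-1}-y)^{-1}
\]
satisfy $fg=qgf$; see \cite{Fr,SV}. For $v=(v_1,v_2)$, we have $v(f)=|v_2|-|v_1|$. So four directions vanish on $f$, and Theorem~\ref{thm:q} shows that $(f,g)$ does not generate $\cF$. Indeed, both elements are fixed by $(x,y)\mapsto(x^{-1},y^{-1})$.
\end{Example}

\begin{Example}
In $\cD$, take $f=\partial^2-x$ and $g=-\partial$. Then $M$ is the Airy connection given by $\partial^2-x-c$, and $r=2$. The slopes of $H_\infty$ are $\frac32,\frac32,\frac12,\frac12$. So $\delta(H_\infty)=8=2r^2$, and we are in case $(b)$ of Lemma~\ref{lem:choice}. The Fourier transform has rank one.
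\end{Example}

\end{document}
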